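\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.9cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\norm}[2][]{\left\|#2\right\|_{#1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\divg}{div}

\newenvironment{enumroman}{\begin{enumerate}
\renewcommand{\theenumi}{$(\roman{enumi})$}
\renewcommand{\labelenumi}{$(\roman{enumi})$}}{\end{enumerate}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title{\bf Nonexistence and finiteness results for autonomous superlinear Dirichlet problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that in every dimension $N \ge 2$ the Dirichlet problem for $-\Delta u = g(u)$ in a bounded domain may have no solution, although $g$ is smooth, increasing, subcritical, and superlinear at both $+\infty$ and $-\infty$. We also prove that it may have only finitely many solutions when $g(0) = g'(0) = 0$ and $g(s)/|s|$ is strictly increasing. There are infinitely many solutions in both situations when $N = 1$, and in the second when $g$ is odd. Our domain is smooth except at one boundary point, and $g(s)/s$ tends to infinity slowly. The proof uses a gluing theorem for jumping nonlinearities to construct a domain whose Fu\v c\'\i k spectrum misses a half-line.
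\end{abstract}

\section{Introduction and main results}

Superlinear elliptic problems are among the main applications of critical point theory. For a bounded domain $\Omega \subset \R^N$, consider
\begin{equation} \label{1.1}
\left\{\begin{aligned}
- \Delta u & = g(u) && \text{in } \Omega\\
u & = 0 && \text{on } \partial \Omega,
\end{aligned}\right.
\end{equation}
where $g \in C^1(\R)$ has subcritical growth and
\begin{equation} \label{1.2}
\frac{g(s)}{s} \to + \infty \quad \text{as } |s| \to \infty.
\end{equation}
When $N = 1$, condition \eqref{1.2} alone gives infinitely many solutions (see Ehrmann \cite{E} and Fu\v c\'\i k and Lovicar \cite{FL}). Struwe \cite{S2} obtained infinitely many radial solutions in a ball under growth restrictions. In a general domain, Ambrosetti and Rabinowitz \cite{AR} assumed that $g(0) = g'(0) = 0$ and that, for some $\mu > 2$,
\begin{equation} \label{1.3}
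0 < \mu \int_0^s g(r)\, dr \le s\, g(s) \quad \text{for large } |s|.
\end{equation}
They found a positive and a negative solution, and an unbounded sequence of solutions when $g$ is odd. Wang \cite{W} found a third nontrivial solution without oddness. In these results \eqref{1.3} can be replaced by \eqref{1.2} together with
\begin{equation} \label{1.4}
g(0) = g'(0) = 0, \qquad g(s)/|s| \text{ is strictly increasing on } \R \setminus \set{0}
\end{equation}
(see Liu and Wang \cite{LW} and Szulkin and Weth \cite{SW}). In particular, an odd subcritical $g$ satisfying \eqref{1.2} and \eqref{1.4} gives infinitely many solutions in every bounded domain, smooth or not.

It is a long-standing question whether superlinear problems still have infinitely many solutions when oddness is dropped (see Rabinowitz \cite{R2} and Struwe \cite{S3}). Bahri and Berestycki \cite{BB}, Struwe \cite{S1}, Rabinowitz \cite{R1}, and Bahri and Lions \cite{BL} proved that they do for lower order perturbations of odd nonlinearities, in restricted ranges of exponents (see also Molle and Passaseo \cite{MP}). A positive answer under \eqref{1.3} was recently announced by Li and Li \cite{LL}. As far as we know, if nothing is assumed near $s = 0$, it has remained open whether \eqref{1.2} and subcritical growth guarantee even one solution of \eqref{1.1} when $N \ge 2$.

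In this paper we show that they do not, and that oddness cannot be dropped from the multiplicity theorem under \eqref{1.4}. By a solution we mean a weak solution in $H^1_0(\Omega)$, and smooth means $C^\infty$.

\begin{theorem} \label{T1}
For every $N \ge 2$ there is a bounded domain $\Omega \subset \R^N$, whose boundary is smooth except at one point, with the following property. Each of the two situations below occurs for some smooth, strictly increasing function $g$ that satisfies \eqref{1.2} and $|g(s)| \le C\, (1 + |s|) \log\, (2 + |s|)$:
\begin{enumroman}
\item \label{T1.i} problem \eqref{1.1} has no solution;
\item \label{T1.ii} $g$ satisfies \eqref{1.4} and problem \eqref{1.1} has only finitely many solutions.
\end{enumroman}
\end{theorem}

The asymmetry needed is small. In both cases $g(s)/|g(-s)|$ tends to a limit $\theta > 1$ as $s \to + \infty$, and $\Omega$ can be chosen so that $\theta$ is as close to $1$ as we like. We stress that our nonlinearities do not satisfy \eqref{1.3} and that the construction needs the singular boundary point. So Theorem \ref{T1} does not decide the multiplicity question under \eqref{1.3}, or in smooth domains.

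Since $g$ does not depend on $x$, the obstruction to solvability has to come from the shape of $\Omega$. Let $s^\pm = \max \set{\pm s, 0}$ and
\[
f(s) = \theta s^+ - s^-,
\]
and consider, for $t > 0$, the problem
\begin{equation} \label{1.5}
- \Delta u = t f(u), \qquad u \in H^1_0(\Omega).
\end{equation}
It has a nontrivial solution exactly when $(\theta t, t)$ belongs to the spectrum introduced by Fu\v c\'\i k \cite{F} and Dancer \cite{D1}. The set of such $t$ is unbounded when $\theta = 1$, and for every $\theta > 0$ when $N = 1$. Let $\chi(s) = e^{-1/s^2}$, $\chi(0) = 0$, and let $f_0 = \chi f$, which is a smooth function with bounded derivative. We will deduce Theorem \ref{T1} from the following result.

\begin{theorem} \label{T2}
Let $N \ge 2$. For every $\theta > 1$ sufficiently close to $1$ there is a bounded domain $\Omega \subset \R^N$, whose boundary is smooth except at one point, such that
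\begin{enumroman}
\item \label{T2.i} problem \eqref{1.5} has only the trivial solution for every $t \ge 1$;
\item \label{T2.ii} the equation $- \Delta u = f(u) + 1$ has no solution in $H^1_0(\Omega)$;
\item \label{T2.iii} every solution of $- \Delta u = f_0(u)$ in $H^1_0(\Omega)$ is nondegenerate.
\end{enumroman}
\end{theorem}

Gallou\"et and Kavian \cite{GK} and Ruf \cite{Ru} showed that near a suitable simple eigenvalue there is a short interval of values of $t$ for which the inhomogeneous version of \eqref{1.5} is not always solvable. We attach infinitely many small rooms, whose intervals of this kind cover $[1,\infty)$, to a chain of thin plates. The difficulty is that each room has its own spectrum, both below and above its interval. We remove the lower part by means of larger rooms and the upper part by means of smaller ones. The gluing theorem of the next section does both.

\section{A gluing theorem}

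Throughout, $1 < \theta \le 2$, functions are extended by zero outside their domains, and $\partial_n$ is the inner normal derivative. The open sets in any one argument lie in a fixed ball.

For a bounded open set $D$, let $G_D$ be the Dirichlet Green operator and let $w_D = G_D 1$. The kernel of $G_D$ is symmetric, nonnegative, and increasing in $D$. The operator is compact on $L^1$ and on $L^\infty$, with norm $\sup w_D$. Set $d(D,D') = \norm{G_D - G_{D'}}$; by symmetry this operator norm is the same on $L^1$ and on $L^\infty$. Comparing both sets with $D \cap D'$ and using the maximum principle gives
\begin{equation} \label{2.1}
d(D,D') \le \sup_{D \setminus D'} w_D + \sup_{D' \setminus D} w_{D'}.
\end{equation}

We need two standard facts about the inequality $|\Delta u| \le \Lambda |u|$. First, if $u$ is continuous in a ball $B_{2 \rho}$, $\rho \le 1$, and satisfies this inequality where $u \ne 0$, then $\Delta |u| \ge - \Lambda |u|$ in $B_{2 \rho}$, and hence
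\begin{equation} \label{2.2}
\sup_{B_\rho} |u| \le C(N,\Lambda)\, \rho^{-N} \int_{B_{2 \rho}} |u|\, dx.
\end{equation}
Second, by unique continuation, a function $u \not\equiv 0$ that satisfies the inequality in a domain is nonzero almost everywhere (see de Figueiredo and Gossez \cite{FG}). Consequently $u$ and $\partial_n u$ cannot both vanish on a smooth open piece of the boundary.

Suppose that $D$ is regular for the Dirichlet problem. A \emph{port} of $D$ is a closed $(N-1)$-dimensional disk $\Pi \subset \partial D$ in a neighborhood of which $D$ coincides with a half-space. Let $\HH(D,\Pi)$ be the cone of nonnegative harmonic functions in $D$ that vanish continuously on $\partial D \setminus \Pi$.

We say that a bounded open set $D$ \emph{blocks} a cone $\mathcal C \ni 0$ at $t$ if the equation
\begin{equation} \label{2.3}
v = h + t\, G_D f(v), \qquad v \in L^1(D)
\end{equation}
has no solution $v \ne 0$ with $h \in \mathcal C$. We use the cones $\set{0}$, $\pm \HH(D,\Pi)$, and $\set{c\, w_D : c \ge 0}$. In the last case we say that $D$ \emph{blocks constants}. By the usual bootstrap argument, solutions of \eqref{2.3} with $h = c\, w_D$ are bounded and belong to $H^1_0(D)$, and solutions with $h \in \pm \HH(D,\Pi)$ are continuous in $\R^N \setminus \Pi$.

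Let $\Sigma(D)$ be the set of $t > 0$ at which $D$ does not block $\set{0}$, that is, for which \eqref{1.5} has a nontrivial solution in $D$. Blocking any cone at $t$ implies $t \notin \Sigma(D)$. We call $D$ \emph{nondegenerate} if $- \Delta - f_0'(u)$ has trivial kernel in $H^1_0(D)$ for every solution $u \in H^1_0(D)$ of $- \Delta u = f_0(u)$. All these properties are stable.

\begin{proposition} \label{P1}
Let $d(D_n,D) \to 0$ and $t_n \to t > 0$. The following hold for large $n$.
\begin{enumroman}
\item If $t \notin \Sigma(D)$, then $t_n \notin \Sigma(D_n)$.
\item If $D$ blocks constants at $t$, then $D_n$ blocks constants at $t_n$.
\item \label{P1.iii} Suppose that $D$ and $D_n$ are regular for the Dirichlet problem and coincide in a fixed neighborhood of a port $\Pi$, and let $\sigma = \pm 1$. If $D$ blocks $\sigma \HH(D,\Pi)$ at $t$, then $D_n$ blocks $\sigma \HH(D_n,\Pi)$ at $t_n$.
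\item \label{P1.iv} If $1 \notin \Sigma(D)$ and $D$ is nondegenerate, then $D_n$ is nondegenerate.
\end{enumroman}
\end{proposition}

\begin{proof}
We first show that, in the setting of \ref{P1.iii}, an $L^1$-bounded sequence $h_n \in \HH(D_n,\Pi)$ has a subsequence converging in $L^1$ to an element of $\HH(D,\Pi)$. Fix a smooth domain $V$ that has $\Pi$ as a port and is contained in $D$ and in all the $D_n$. In $V$ the $h_n$ are Poisson integrals of measures of bounded mass, so they are bounded in $L^q(V)$ for $q < N/(N-1)$. Hence a subsequence converges in $L^1(V)$. By reflection, it also converges smoothly up to the flat boundary at points near $\Pi$ but not on it. If $\zeta$ is a cutoff function equal to $1$ near $\Pi$ and supported close to $\Pi$, then
\[
h_n = \zeta h_n + G_{D_n} (2\, \nabla \zeta \cdot \nabla h_n + h_n\, \Delta \zeta).
\]
Passing to the limit in this identity proves the claim.

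If one of the first three statements fails, then along a subsequence $v_n = h_n + t_n G_{D_n} f(v_n)$, where $\norm[1]{v_n} = 1$ and $h_n$ lies in the relevant cone. The $h_n$ are bounded in $L^1$, so a subsequence converges to an element $h$ of the corresponding cone for $D$. Since $G_D$ is compact, a further subsequence of $v_n$ converges to a solution $v \ne 0$ of \eqref{2.3}, a contradiction.

If \ref{P1.iv} fails, then along a subsequence $u_n = G_{D_n} f_0(u_n)$ and $\psi_n = G_{D_n} (f_0'(u_n)\, \psi_n)$ with $\norm[\infty]{\psi_n} = 1$. The $u_n$ are bounded in $L^\infty$. Otherwise, since $f_0 - f$ is bounded, a subsequence of $u_n/\norm[\infty]{u_n}$ would converge to a nontrivial solution of $v = G_D f(v)$. So subsequences of $u_n$ and $\psi_n$ converge uniformly, and we obtain a degenerate solution in $D$.
\end{proof}

The next lemma determines the sign of a solution in a small hole in a flat wall.

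\begin{lemma} \label{L1}
Let $B$ be a ball centered at $0$ and let $\kappa_n \to 0$. Suppose that $u_n \in C(B)$ vanishes on the wall $\set{x_N = 0,\, |x| \ge \kappa_n}$ and satisfies $|\Delta u_n| \le \Lambda |u_n|$ off the wall. Suppose that $u_n \to u$ in $L^1(B)$, where $u$ vanishes on $\set{x_N = 0}$ and is $C^1$ up to this hyperplane from each side. Let $\alpha$ be the sum of the two inner normal derivatives of $u$ at $0$. If $\alpha \ne 0$, then $\alpha u_n \ge 0$ on the hole $\set{x_N = 0,\, |x| < \kappa_n}$ for large $n$.
\end{lemma}

\begin{proof}
We may assume that $\alpha > 0$. Let $e_n(x) = u_n(x',x_N) + u_n(x',-x_N)$. Since $u = O(|x|)$, by \eqref{2.2} there is a constant $K$ such that, for each small $\rho$ and all $n \ge n(\rho)$, we have $|\Delta e_n| \le K \rho$ in $B_\rho$ off the wall. By elliptic estimates, $u_n \to u$ in $C^1$ up to the wall on each side, locally away from $0$. So we can fix $\rho$ with $K \rho^2 \le \alpha/2$ such that $e_n \ge \alpha |x_N|/2$ on $\partial B_\rho$ for large $n$. The function
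\[
e_n - \frac{\alpha}{4}\, |x_N| - \frac{K \rho}{2}\, x_N^2
\]
is then superharmonic in $B_\rho$ off the wall, zero on the wall, and nonnegative on $\partial B_\rho$. Hence it is nonnegative in $B_\rho$. On the hole it equals $2 u_n$.
\end{proof}

Now let $S, D_1, \dots, D_m$ be pairwise disjoint smooth bounded domains such that the closures of the $D_i$ are also pairwise disjoint. Let $\Pi_i$ be a common port of $S$ and $D_i$, and let $y_i$ be a point in its relative interior. Let $\Pi$ be a port of $S$ that meets none of the $\overline{D_i}$. For small $\kappa \ge 0$, set
\[
W_\kappa = S \cup \bigcup_{i=1}^m \big(D_i \cup B_\kappa(y_i)\big).
\]
Thus $W_0$ is the disjoint union of the pieces, and $W_\kappa$ is obtained from it by opening a hole of radius $\kappa$ at each $y_i$. For $\kappa > 0$, $W_\kappa$ is connected and regular for the Dirichlet problem.

\begin{theorem} \label{T3}
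Let $I \subset (0,\infty)$ be a compact interval and let $F \subset I$ be finite. Assume that
\begin{enumerate}
\item[$(a_1)$] $\theta t\, \sup w_S < 1$ for $t \in I$;
\item[$(a_2)$] the sets $F,\, \Sigma(D_1) \cap I, \dots, \Sigma(D_m) \cap I$ are pairwise disjoint;
\item[$(a_3)$] $\partial_n v(y_i) \ne 0$ for every nontrivial solution $v$ of \eqref{1.5} in $D_i$ with $t \in I$;
\item[$(a_4)$] for every $t$ in one of the sets in $(a_2)$ and each $\sigma = \pm 1$, some $D_l$ blocks $\sigma \HH(D_l,\Pi_l)$ at $t$.
\end{enumerate}
Then $d(W_\kappa,W_0) \to 0$ as $\kappa \to 0$. Moreover, for all small $\kappa > 0$, $\Sigma(W_\kappa) \cap I = \emptyset$ and $W_\kappa$ blocks both cones $\pm \HH(W_\kappa,\Pi)$ at every $t \in F$.
\end{theorem}

\begin{proof}
In each piece, $w_{W_\kappa} - w_{W_0}$ is harmonic, uniformly bounded, and zero on the boundary outside the holes. So it tends to $0$ in $L^1$. Since $\Delta w_{W_\kappa} \ge -1$ in $\R^N$, the mean value inequality gives
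\[
\limsup_{\kappa \to 0}\, \sup_{B_\kappa(y_i)} w_{W_\kappa} \le \sup_{B_\rho(y_i)} w_{W_0} + \rho^2
\]
for every $\rho > 0$. The right-hand side tends to $0$ with $\rho$, so $d(W_\kappa,W_0) \to 0$ by \eqref{2.1}.

Suppose that the second assertion fails. Then there are $\kappa_n \to 0$, $t_n \to t$ in $I$, a sign $\sigma_0$, and functions $h_n \in \HH(W_{\kappa_n},\Pi)$ and $u_n \ne 0$ such that
\[
u_n = \sigma_0 h_n + t_n\, G_{W_{\kappa_n}} f(u_n),
\]
where either $h_n = 0$ for all $n$, or $t_n = t \in F$ for all $n$. We pass to subsequences without comment. Let $M_n$ and $M_{n,i}$ be the $L^1$ norms of $u_n$ on $S$ and on $D_i$. They are positive by unique continuation. Let $k_{n,i}$ and $k'_{n,i}$ be the harmonic functions in $D_i$ and in $S$ that equal $u_n$ on the $i$th hole and vanish on the rest of the boundary. Then
\begin{align}
u_n & = k_{n,i} + t_n\, G_{D_i} f(u_n) && \text{in } D_i, \label{2.4}\\
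u_n & = \sigma_0 h_n' + \sum_{i=1}^m k'_{n,i} + t_n\, G_S f(u_n) && \text{in } S. \label{2.5}
\end{align}
Here $h_n'$ is $h_n$ minus the harmonic extension to $S$ of its values on the holes, so $h_n' \in \HH(S,\Pi)$ by the maximum principle. By \eqref{2.2},
\begin{equation} \label{2.6}
\norm[1]{k_{n,i}} + \norm[1]{k'_{n,i}} \le C \kappa_n^{N-1}\, (M_n + M_{n,i}).
\end{equation}

We may assume that each ratio $M_{n,i}/M_n$ has a limit in $[0,\infty]$. Call $i$ \emph{dominant} if this limit is infinite. In that case \eqref{2.4} and \eqref{2.6} show that $u_n/M_{n,i}$ converges in $L^1(D_i)$ to a nontrivial solution of \eqref{1.5}, so $t \in \Sigma(D_i)$. By $(a_2)$, no other index is dominant and $t \notin F$, so $h_n = 0$. Since $u_n/M_{n,i} \to 0$ in $L^1(S)$, it follows from $(a_3)$ and Lemma \ref{L1} that $u_n$ has a fixed sign on the $i$th hole. Hence $k'_{n,i}$ lies in one of the cones $\pm \HH(S,\Pi_i)$.

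If $i$ is not dominant, then $k'_{n,i}/M_n \to 0$ in $L^1$ by \eqref{2.6}. Divide \eqref{2.5} by $M_n$ and use the compactness established in the proof of Proposition \ref{P1}. We find that $u_n/M_n \to v$ in $L^1(S)$, where
\[
\norm[1]{v} = 1, \qquad v = \sigma h + t\, G_S f(v)
\]
for some sign $\sigma$. Here $h \in \HH(S,\Pi_i)$ if $i$ is dominant, and $h \in \HH(S,\Pi)$ if no index is dominant. In the latter case $h = 0$ unless $t \in F$. Write $t f(v) = q v$, where $t \le q(x) \le \theta t$. By $(a_1)$,
\[
\sigma v = \sum_{k=0}^\infty (G_S\, q)^k h \ge h.
\]
Since $v \ne 0$, we have $h \ne 0$. Therefore $t$ belongs to one of the sets in $(a_2)$.

By $(a_4)$, some $D_l$ blocks $\sigma \HH(D_l,\Pi_l)$ at $t$. Then $t \notin \Sigma(D_l)$, so $l$ is not dominant, and $u_n/M_n \to 0$ in $L^1(D_l)$ by \eqref{2.4} and \eqref{2.6}. On the side of $S$, the Hopf lemma gives $\sigma \partial_n v(y_l) \ge \partial_n h(y_l) > 0$. By Lemma \ref{L1}, $k_{n,l} \in \sigma \HH(D_l,\Pi_l)$ for large $n$. But $D_l$ blocks this cone at $t_n$ by Proposition \ref{P1}, so \eqref{2.4} gives $M_{n,l} = 0$, a contradiction.
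\end{proof}

\begin{remark}
Dancer \cite{D2} joined domains by narrow passages in order to produce solutions of nonlinear problems, and Hempel et al.\ \cite{HSS} used infinite chains of rooms to prescribe the essential spectrum of the Neumann Laplacian. In Theorem \ref{T3} the holes destroy solutions: $\Sigma(W_0)$ may meet $I$, while $\Sigma(W_\kappa)$ does not.
\end{remark}

\section{Proof of Theorem \ref{T2}}

To verify $(a_2)$ and $(a_3)$ we perturb the boundary. The following lemma adapts the transversality method of Saut and Temam \cite{ST} and Henry \cite{H} to the nonsmooth function $f$.

\begin{lemma} \label{L2}
Let $D$ be a smooth bounded domain, $B$ a ball centered on $\partial D$, $I \subset (0,\infty)$ a compact interval, and $E \subset I$ a finite set. There are vector fields $X \in C^\infty_c(B,\R^N)$, arbitrarily small in $C^2$, such that $D_X = (\mathrm{id} + X)(D)$ has the following properties.
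\begin{enumroman}
\item \label{L2.i} Up to positive multiples of $u$, problem \eqref{1.5} in $D_X$ has only finitely many nontrivial solutions $(u,t)$ with $t \in I$, and none with $t \in E$.
\item \label{L2.ii} If $1 \notin \Sigma(D)$, then $D_X$ is nondegenerate.
\end{enumroman}
\end{lemma}

\begin{proof}
Pulled back to $D$, problem \eqref{1.5} in $D_X$ becomes $\Phi(u,t,X) = 0$ in $H^{-1}(D)$, where
\[
\langle \Phi(u,t,X), \psi \rangle = \int_D \big(A^{-T} \nabla u \cdot A^{-T} \nabla \psi - t f(u)\, \psi\big) \det A\, dx
\]
and $A$ is the Jacobian matrix of $\mathrm{id} + X$. The set $Z$ of solutions $(u,t)$ of $\Phi(u,t,0) = 0$ with $\norm[2]{u} = 1$ and $t \in I$ is compact in $H^1_0(D) \times I$. For small $X$, the normalized solutions with $t \in I$ lie in any given neighborhood of $Z$. The same is true with $t$ fixed.

Let $(u,t) \in Z$. Since $u \ne 0$ almost everywhere, $f : H^1_0 \to L^2$ is strictly differentiable at $u$. Indeed, $f(v) - f(v') - f'(u)(v - v')$ is bounded by $|v - v'|$ and vanishes where $u$, $v$, $v'$ have the same strict sign. The measure of the remaining set tends to $0$ as $v, v' \to u$. So the $L^2$ norm of this difference is $o(\norm[H^1_0]{v - v'})$ by the H\"older and Sobolev inequalities. Thus $\Phi$ is strictly differentiable at $(u,t,0)$. Its partial derivative $L = - \Delta - t f'(u)$ is Fredholm of index zero and depends continuously on $(u,t) \in Z$.

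If $L \psi = 0$, then $u, \psi \in W^{2,r}(D)$ for all finite $r$, and integration by parts gives
\begin{align*}
\langle \partial_X \Phi\, [X], \psi \rangle & = \int_D \Big[\big(\nabla u \cdot \nabla \psi - t f(u)\, \psi\big) \divg X - \nabla u \cdot (\nabla X + \nabla X^T)\, \nabla \psi\Big] dx\\
& = \int_{\partial D} \partial_n u\; \partial_n \psi\; X \cdot n\, dS,
\end{align*}
where $n$ is the inner normal. If this vanishes for all $X \in C^\infty_c(B,\R^N)$, then $\psi = 0$ by unique continuation. Hence the derivative of $\Phi$ with respect to $(u,X)$ is onto. Since $Z$ is compact, this remains true at all points of $Z$ when $X$ is restricted to a suitable space $\mathcal X$ of finite dimension $\nu \ge 1$. Since $L u = 0$, the derivative of $(\Phi, \norm[2]{u}^2 - 1)$ with respect to $(u,X)$ is also onto.

We now apply the inverse function theorem for strictly differentiable maps (see Leach \cite{Le}). Near $(u,t,0)$, the set of normalized solutions with $X \in \mathcal X$ is contained in a Lipschitz image of a ball in $\R^\nu$. With $t$ fixed, it is contained in a Lipschitz image of a ball in $\R^{\nu - 1}$. Finitely many such images contain all normalized solutions with $X$ small and $t \in I$, respectively $t \in E$. Project them to $\mathcal X$. By the area formula, almost every $X$ has finitely many preimages in the first case and none in the second. So \ref{L2.i} holds for almost every small $X \in \mathcal X$.

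If $1 \notin \Sigma(D)$, the solutions of $- \Delta u = f_0(u)$ in $D_X$ are uniformly bounded for small $X$, as in the proof of Proposition \ref{P1}. The zero solution is nondegenerate since $f_0'(0) = 0$, so the nontrivial solutions in $D$ form a compact set. The computation above applies to them with $f_0$ in place of $t f$. After enlarging $\mathcal X$, the nontrivial solutions $(u,X)$ with $X$ small therefore form a $C^1$ manifold of dimension $\nu$. By Sard's theorem, almost every small $X$ is a regular value of its projection to $\mathcal X$, which gives \ref{L2.ii}.
\end{proof}

By \eqref{2.1}, $d(D_X,D) \to 0$ as $X \to 0$ in $C^2$, so Proposition \ref{P1} applies to these perturbations. Also, the zero set of the normal derivative of a nontrivial solution is closed and nowhere dense in the boundary. So when \ref{L2.i} holds, the relative interior of every port contains a point $y$ such that
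\begin{equation} \label{3.1}
\partial_n u(y) \ne 0 \quad \text{for all nontrivial solutions of \eqref{1.5} with } t \in I.
\end{equation}

Next we construct a model room. The expansion at a simple eigenvalue used here is the one underlying \cite{GK,Ru}.

\begin{lemma} \label{L3}
There is a smooth bounded domain $D \subset \set{x_N > 0}$ with ports $\Pi_\pm \subset \set{x_N = 0}$ that has the following property. For every $\theta > 1$ sufficiently close to $1$, there are $0 < t' < t''$ such that $D$ blocks $\HH(D,\Pi_+)$, $- \HH(D,\Pi_-)$, and constants at every $t \in [t',t'']$.
\end{lemma}

\begin{proof}
The box $(0,3) \times (0,1)^{N-1}$ has the simple eigenvalue $N \pi^2$, with eigenfunction $\prod_i \sin \pi x_i$. This function is positive in two unit cubes and negative in one. Rounding the edges slightly, we obtain a smooth domain $D$ with ports $\Pi_\pm$ in its bottom face, a simple eigenvalue $\lambda$, and an eigenfunction $\varphi$ such that
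\[
\int_D \varphi^2\, dx = 1, \qquad P := \int_D (\varphi^+)^2\, dx > \frac{3}{5}, \qquad \int_D \varphi\, dx > 0, \qquad \pm \partial_n \varphi > 0 \text{ on } \Pi_\pm.
\]
A function $h \in \HH(D,\Pi_\pm)$ is the Poisson integral of a measure $\omega \ge 0$ on $\Pi_\pm$. It satisfies $\lambda \int h \varphi\, dx = \int \partial_n \varphi\, d\omega$ and $\norm[1]{h} = \int \partial_n w_D\, d\omega$. Moreover, $\lambda \int w_D\, \varphi\, dx = \int \varphi\, dx > 0$. So there is $c > 0$ such that
\begin{equation} \label{3.2}
\int_D h \varphi\, dx \ge c \norm[1]{h}
\end{equation}
for all $h$ in the three cones of the statement.

Let $\theta = 1 + \varepsilon$, and let $[t',t'']$ consist of the numbers $t = \lambda\, (1 - \varepsilon s)$ with $2/5 \le s \le 3/5$. Multiplying \eqref{2.3} by $\varphi$ and integrating gives
\begin{equation} \label{3.3}
\int_D h \varphi\, dx + \varepsilon \int_D \big((1 - \varepsilon s)\, v^+ - s v\big)\, \varphi\, dx = 0.
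\end{equation}
Suppose that there are solutions with $\norm[1]{v} = 1$ along a sequence $\varepsilon \to 0$. By \eqref{3.2} and \eqref{3.3}, $\norm[1]{h} = O(\varepsilon)$. So, along a subsequence, $s$ converges and $v \to a \varphi$ in $L^1$ with $a \ne 0$. The second integral in \eqref{3.3} then tends to $a\, (P - s)$ if $a > 0$, and to $|a|\, (s - 1 + P)$ if $a < 0$. Both limits are positive, which contradicts \eqref{3.2} and \eqref{3.3}.
\end{proof}

We now prove Theorem \ref{T2}. Fix $\theta$, $D$, $t'$, $t''$ as in Lemma \ref{L3}.

\medskip \noindent {\em The rooms.}
Choose $t_\ast \in (0,t')$ such that $\theta t_\ast$ is less than the first eigenvalue of $D$, so that $\Sigma(D) \subset (t_\ast,\infty)$. Set
\[
\tau = t''/t_\ast, \qquad I_j = [\tau^j,\tau^{j+1}], \quad j \ge 0.
\]
Perturb the top face of $D$ slightly by Lemma \ref{L2}, with $I = [t_\ast,\tau t'']$. By Proposition \ref{P1}, all the properties above persist. In addition, $\Sigma(D) \cap (0,\tau t'']$ is now finite, and there are points $y_\pm$ in the relative interiors of $\Pi_\pm$ at which \eqref{3.1} holds.

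A \emph{room} is a translate $R$ of $\rho^{-1/2} D$, where $\rho > 0$. We call it positive or negative according to whether it is to be attached at the image of $y_+$ or of $y_-$. We have $\Sigma(R) = \rho\, \Sigma(D)$, and the conclusion of Lemma \ref{L3} holds for $R$ on the interval $J(R) = (\rho t',\rho t'')$.

For each $j \ge 0$ choose a finite family $\mathcal R_j$ of rooms, of cardinality independent of $j$, such that every $J(R)$ meets $I_j$, the intervals of the positive rooms cover $I_j$, and so do those of the negative rooms. For $R \in \mathcal R_j$ we have $\rho > \tau^j/t''$. Hence $R$ has diameter $O(\tau^{-j/2})$,
\begin{equation} \label{3.4}
\Sigma(R) \subset (\tau^{j-1},\infty),
\end{equation}
and $E(R) = \Sigma(R) \cap [1,\tau^{j+1}]$ is finite. By adjusting the factors $\rho$ slightly, one room at a time, we arrange that the sets $E(R)$ are pairwise disjoint and do not contain $1$. Their union $E$ is locally finite by \eqref{3.4}. Set
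\[
F_j = \bigcup_{R \in \mathcal R_{j+1}} E(R) \cap [1,\tau^{j+1}].
\]
Then $F_j \subset I_j$, again by \eqref{3.4}.

\medskip \noindent {\em The plates.}
Let $p_j = - K \tau^{-j/2}$ with $K$ large, and let $b_j = (\theta \tau^{j+1})^{-1/2}$. Let $S_j$ be the box
\[
(p_j,p_{j+1}) \times (p_j,-p_j)^{N-2} \times (-b_j,0)
\]
with its edges rounded, so slightly that $S_j$ and $S_{j+1}$ have a common port $\Gamma_j \subset \set{x_1 = p_{j+1}}$. Since $w_{S_j} \le b_j^2/8$, the plate $S_j$ satisfies $(a_1)$ on $[1,\tau^{j+1}]$. In particular, $\Sigma(S_j)$ does not meet this interval. For large $K$ we can stand the rooms of $\mathcal R_j$ on the flat part of the top face of $S_j$, so that their closures are pairwise disjoint and lie in $\set{p_j < x_1 < p_{j+1}}$. The plates and rooms accumulate only at the origin.

\medskip \noindent {\em The induction.}
We construct smooth domains $\Omega_j \subset \set{p_0 < x_1 < p_{j+1}}$, $j \ge 0$, having $\Gamma_j$ as a port, such that
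\begin{enumerate}
\item[$(P_1)$] $\Sigma(\Omega_j) \cap [1,\tau^{j+1}] = \emptyset$, and $\Omega_j$ blocks constants at $1$;
\item[$(P_2)$] $\Omega_j$ blocks both cones $\pm \HH(\Omega_j,\Gamma_j)$ at every $t \in F_j$;
\item[$(P_3)$] $\Omega_j$ is nondegenerate and satisfies \ref{L2.i} of Lemma \ref{L2} for the interval $I_{j+1}$ and the set $E \cap I_{j+1}$.
\end{enumerate}
To obtain $\Omega_j$, we apply Theorem \ref{T3} with $S = S_j$, $\Pi = \Gamma_j$, $I = [1,\tau^{j+1}]$, and $F = F_j$. The $D_i$ are the rooms of $\mathcal R_j$ and, if $j \ge 1$, the domain $\Omega_{j-1}$. The latter is attached at a point of $\Gamma_{j-1}$ where \eqref{3.1} holds.

Conditions $(a_1)$ and $(a_3)$ hold by construction. Condition $(a_2)$ holds because the sets $E(R)$ are pairwise disjoint and $\Sigma(\Omega_{j-1}) \cap I \subset I_j \setminus E$. To check $(a_4)$, let $t$ belong to one of the sets in $(a_2)$. If $t \in I_j$, then a positive room and a negative room of $\mathcal R_j$ block the two signs. If $t < \tau^j$, then $t \in E(R)$ for some $R \in \mathcal R_j$. Hence $t \in F_{j-1}$, and $\Omega_{j-1}$ blocks both signs.

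The set $W_0$ blocks constants at $1$. Indeed, one of its components does, namely a room if $j = 0$ and $\Omega_{j-1}$ otherwise, and $1 \notin \Sigma(W_0)$. By Theorem \ref{T3} and Proposition \ref{P1}, $W_\kappa$ satisfies $(P_1)$ and $(P_2)$ for small $\kappa > 0$.

Fix such a $\kappa$. The boundary of $W_\kappa$ is smooth outside the compact contact set $\bigcup_i (\partial S \cap \partial D_i)$, which does not meet $\Gamma_j$. So $W_\kappa$ is an increasing union of smooth domains that coincide with it outside a prescribed small neighborhood of the contact set. To see this, let $\eta \ge 0$ be a cutoff function that is positive on the contact set. Write $W_\kappa = \set{\xi > 0}$, where $\xi$ is smooth and $\nabla \xi \ne 0$ on $\partial W_\kappa \cap \set{\eta = 0}$. For small regular values $\delta > 0$ of $\xi/\eta$, take the component of $\set{\xi > \delta \eta}$ containing a fixed point. These domains tend to $W_\kappa$ in the distance $d$ by \eqref{2.1}, so they eventually satisfy $(P_1)$ and $(P_2)$.

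Finally, perturb one of them slightly by Lemma \ref{L2}, in a ball whose closure lies in $\set{p_j < x_1 < p_{j+1}}$. This gives $(P_3)$ and preserves $(P_1)$ and $(P_2)$. The result is $\Omega_j$.

The construction allows us to make $d(W_0,\Omega_j)$ as small as we wish, to keep any given compact subset of $\Omega_{j-1}$ inside $\Omega_j$, and to have $\Omega_j = \Omega_{j-1}$ in $\set{x_1 < p_{j-1}}$.

\medskip \noindent {\em The limit.}
Let $U_j$ be the disjoint union of $\Omega_j$ and all plates and rooms with index greater than $j$. By $(P_1)$ and \eqref{3.4}, $\Sigma(U_j) \cap [1,\tau^j] = \emptyset$ and $U_j$ blocks constants at $1$. For large $j$, the components of $U_j$ other than $\Omega_j$ have first eigenvalue greater than $\sup |f_0'|$, so $U_j$ is also nondegenerate. By Proposition \ref{P1}, there is $\varepsilon_j > 0$ such that these properties of $U_j$ are shared by every open set $U$ with $d(U,U_j) \le \varepsilon_j$. At the $k$th step we have $d(U_{k-1},U_k) = d(W_0,\Omega_k)$, so we can require that
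\begin{equation} \label{3.5}
d(U_{k-1},U_k) \le 2^{-k} \min_{j < k}\, \varepsilon_j.
\end{equation}
We also choose increasing compact connected sets $Q_j \subset \Omega_j$, where $Q_j$ contains all points at distance at least $2^{-j}$ from $\R^N \setminus \Omega_j$, and keep $Q_j$ inside $\Omega_{j+1}$.

Let $\Omega$ be the subset of $\set{x_1 < 0}$ that coincides with $\Omega_j$ in $\set{x_1 < p_j}$ for every $j$. It is open and bounded, and its boundary is smooth except at the origin. It is connected because it equals $\bigcup_j Q_j$. Every open subset $U$ of the slab $\set{p_0 < x_1 < 0}$ satisfies $w_U \le |p_0|\, |x_1|/2$, so $d(U_j,\Omega) \le |p_0|\, |p_j| \to 0$ by \eqref{2.1}. Together with \eqref{3.5}, this gives $d(\Omega,U_j) \le \varepsilon_j$ for all $j$. Hence $\Sigma(\Omega) \cap [1,\infty) = \emptyset$, $\Omega$ blocks constants at $1$, and $\Omega$ is nondegenerate. This proves Theorem \ref{T2}. \qed

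\section{Proof of Theorem \ref{T1}}

Let $\theta$ and $\Omega$ be as in Theorem \ref{T2}. For every $T \ge 1$ there is $C(T) \ge 1$ such that
\begin{equation} \label{4.1}
\norm[\infty]{u} \le C(T) \norm[\infty]{e} \quad \text{whenever } u = G_\Omega (t f(u) + e), \quad u, e \in L^\infty(\Omega), \quad 1 \le t \le T.
\end{equation}
Otherwise, normalizing and using the compactness of $G_\Omega$ would contradict Theorem \ref{T2}\,\ref{T2.i}. We take $C(T)$ nondecreasing. By \eqref{4.1}, compactness, and Theorem \ref{T2}\,\ref{T2.ii}, there is $\eta \in (0,1)$ such that
\begin{equation} \label{4.2}
u = G_\Omega (f(u) + 1 + e) \text{ has no solution } u \in L^\infty(\Omega) \text{ if } \norm[\infty]{e} \le 2 \eta.
\end{equation}

Define
\[
t_0 = 1, \qquad \delta_k = \frac{1}{8 \theta\, C(t_{k-1})}, \qquad t_k = t_{k-1} + \delta_k, \quad k \ge 1.
\]
The sequence $\delta_k$ is nonincreasing. Also $t_k \to \infty$, since otherwise $\delta_k$ would be bounded away from $0$. Choose numbers $A_k$ such that
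\begin{equation} \label{4.3}
A_{k+1} \ge 2 A_k, \qquad \delta_k A_k \ge 2 + \sum_{1 \le i < k} \delta_i A_i, \quad k \ge 1,
\end{equation}
where $A_1$ will be taken large, and set
\[
m(s) = \sum_{k=1}^\infty \delta_k\, \chi(s/A_k).
\]
We have $\chi(s) \le \min \set{1,|s|}$ and $|s|\, (1 - \chi(s)) \le 1$. The function $m$ is smooth, even, flat at $0$, and strictly increasing in $|s|$. Moreover, $m(s) \to \infty$ as $|s| \to \infty$, and $m(s) \le C \log\, (2 + |s|)$.

Let $g = g_0 + m f$, where
\[
g_0(s) = 1 + \frac{\theta + 1}{2}\, s + \frac{\theta - 1}{2}\, \sqrt{s^2 + \eta^2} \quad \text{in case \ref{T1.i}}, \qquad g_0 = f_0 \quad \text{in case \ref{T1.ii}}.
\]
In both cases $|g_0 - f| \le 2$, and $g$ is smooth, strictly increasing, and satisfies \eqref{1.2} and the stated growth bound. In case \ref{T1.ii}, $g = (\chi + m) f$ also satisfies \eqref{1.4}.

Let $u$ be a solution of \eqref{1.1}. Since $g$ is subcritical, $M = \norm[\infty]{u}$ is finite. Suppose that $A_k \le M < A_{k+1}$ for some $k \ge 1$. For $|s| \le M$, \eqref{4.3} gives
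\[
|g(s) - t_{k-1} f(s)| \le 2 + \theta \Big(\sum_{i < k} \delta_i A_i + \delta_k M + \delta_k M \sum_{i > k} \frac{M}{A_i}\Big) \le 4 \theta\, \delta_k M.
\]
Then $M \le M/2$ by \eqref{4.1}, which is impossible. So $M < A_1$. Hence $m(M) \le 2 \delta_1$, and \eqref{4.1} with $t = 1$ gives
\[
M \le C(1)\, (2 + 2 \theta\, \delta_1 M) = 2\, C(1) + \frac{M}{4}.
\]
Thus every solution satisfies
\begin{equation} \label{4.4}
\norm[\infty]{u} \le 3\, C(1),
\end{equation}
and this bound does not depend on the choice of the $A_k$. Note also that $m f \to 0$ in $C^1$ on bounded intervals as $A_1 \to \infty$.

In case \ref{T1.i} we have $|g_0 - f - 1| \le \eta$. If $A_1$ is large, then \eqref{4.4} gives $|g(u) - f(u) - 1| \le 2 \eta$ for every solution $u$. By \eqref{4.2}, there is no solution.

In case \ref{T1.ii}, all solutions are nondegenerate if $A_1$ is large. Otherwise we could let $A_1 \to \infty$ and, using \eqref{4.4}, pass to the limit as in the proof of Proposition \ref{P1}\,\ref{P1.iv}. This would give a degenerate solution of $- \Delta u = f_0(u)$, contrary to Theorem \ref{T2}\,\ref{T2.iii}. So the solutions are isolated in $L^\infty(\Omega)$ by the inverse function theorem. By \eqref{4.4} and the compactness of $G_\Omega$ they form a compact set, and hence there are only finitely many. This proves Theorem \ref{T1}. \qed

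\end{document}
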